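\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Existence of Instantons in\\ $Spin(7)$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed Riemannian manifold with holonomy $Spin(7)$ contains instantons for its vector cross product, that is, closed Cayley submanifolds. They are connected and immersed, and can be made to pass through any finite set of points.

We also prove a statement of Hodge type. In an open cone of the fourth homology group, every rational class has a multiple represented by such an instanton. The instantons can be chosen to become equidistributed with respect to any smooth, strictly positive cycle in the class.
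\end{abstract}

\tableofcontents

\section{Introduction}

An $r$-fold \textit{vector cross product} (VCP) on a Riemannian manifold is an alternating product which sends $r$ orthonormal vectors to a unit vector perpendicular to them. By Brown and Gray \cite{BG}, there are four kinds: orientations, almost Hermitian structures, $G_2$-structures and $Spin(7)$-structures. Lee and Leung \cite{LL} call an $(r+1)$-dimensional submanifold preserved by a closed VCP an \textit{instanton}, and study its deformations with a view to counting such objects. This paper concerns the prior question of whether there are any.

For $r=1$, projective manifolds contain many holomorphic curves, and closed symplectic manifolds with integral symplectic class contain approximately holomorphic ones, by Donaldson \cite{D}. For $r=3$, a closed VCP is a torsion-free $Spin(7)$-structure $\Phi$, and the instantons are the Cayley submanifolds of Harvey and Lawson \cite{HL}. The closed examples in the literature depend on how the ambient manifold was built. They are fixed by an involution, or come from a geometry with smaller holonomy (see \cite{J1}, \cite{E}). We prove a general existence theorem.

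\begin{theorem}
\label{T1}Suppose $M$ is a closed connected $8$-manifold with holonomy $Spin(7)$. Then infinitely many closed connected immersed Cayley submanifolds pass through any given finite subset of $M$. Their classes span $H_4(M,\mathbb{Q})$.
\end{theorem}

One can also prescribe the class and the distribution of the instantons. Let $dx\,dP$ be the natural measure on the bundle of Cayley planes of $M$. A \textit{positive cycle} is a closed current of the form
\[
T(\eta)=\int\eta(P)\,f(x,P)\,dx\,dP,\qquad\eta\in\Omega^4(M),
\]
whose density $f$ is smooth and strictly positive.

\begin{theorem}
\label{T2}Suppose $M$ is a closed connected manifold with a torsion-free $Spin(7)$-structure $\Phi$, and the bundle $\Lambda^4_7$ has no nonzero parallel section. Then we have

(1) the classes of positive cycles form an open convex cone in $H_4(M,\R)$, which contains the Poincar\'{e} dual of $[\Phi]$;

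(2) if $T$ is a positive cycle with rational class and $Z\subset M$ is finite, there are integers $k_j>0$ and closed connected immersed Cayley submanifolds $A_j\supset Z$ with
\[
[A_j]=k_j[T],\qquad A_j/k_j\rightarrow T.
\]
Moreover the measures $|A_j|/k_j$ converge to $f\,dx\,dP$.
\end{theorem}

Here $|A|$ is the image of the volume measure of $A$ under its Gauss map. The hypothesis holds for holonomy $Spin(7)$, and also for the product of a circle and a closed $G_2$-manifold with $b_1=0$. Harvey and Lawson \cite{HL2} asked for analogs of the Hodge conjecture in calibrated geometry. Theorem \ref{T2} gives one: a multiple of every rational class is the difference of the classes of two instantons.

The proof has two parts. In section \ref{SApprox} we build closed submanifolds which have very many sheets through each small ball, and whose tangent planes are all nearly Cayley. In section \ref{SExact} we open small necks at some of their double points. An open set of pairs of Cayley planes can be joined by a neck, and the size of each neck is a free parameter. These parameters absorb all obstructions except those coming from sections of $\Lambda^4_7$ over $M$, which are controlled by Stokes' theorem.

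The necks are Lawlor's \cite{La}. They were glued into special Lagrangian submanifolds by Butscher \cite{Bu}, Y.-I. Lee \cite{Lee} and Joyce \cite{J2}, and our charges are modelled on Joyce's balancing conditions. Englebert \cite{E} developed a desingularization theory for Cayley submanifolds. These works start from a given calibrated variety. The use of many small pieces to correct an approximate solution goes back to Taubes \cite{T} and to the doubling constructions of Kapouleas (see \cite{KY}). The improvement by stages in section \ref{SApprox} is in the spirit of Nash and Gromov \cite{Gr}.

\section{Instantons in Flat Space}

In this section we describe the local models in $\R^8$.

\subsection{Cayley Planes}

Recall the decomposition $\Lambda^4=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27}\oplus\Lambda^4_{35}$, and write $V=\Lambda^4_7$. We identify an oriented $4$-plane $P$ with its unit $4$-vector, and define $\tau(P)\in V$ by $\langle\tau(P),\eta\rangle=\eta(P)$. For a suitable normalization of the inner product on $V$,
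\[
\Phi(P)^2+|\tau(P)|^2=1
\]
(\cite{HL}, \cite{LL}). The \textit{angle} of $P$ is $\arccos\Phi(P)\in[0,\pi]$, so the Cayley planes are those of angle zero. We use the following standard facts (\cite{HL}, \cite{J1}, \cite{Mc}).

(i) $Spin(7)$ acts on $V$ through $SO(7)$. Each unit $\sigma\in V$ determines an $SU(4)$-structure $(J,\omega,\Omega)$ with $\Phi=\omega^2/2+\operatorname{Re}\Omega$ and $\sigma=\operatorname{Im}\Omega$. The map $\sigma\mapsto\omega$ identifies $V$ with $\Lambda^2_7$.

(ii) The Cayley planes form a single orbit. For such a plane, the image $E_P\subset V$ of $d\tau_P$ has dimension four. A unit $\sigma$ lies in $E_P$ exactly when $P$ is special Lagrangian for $\sigma$. The map $P\mapsto E_P$ is a double cover of the Grassmannian of $4$-planes in $V$, and $E_{P^\perp}=E_P$.

(iii) The wedge product $\Lambda^1\otimes V\rightarrow\Lambda^5$ is an isomorphism \cite{Fer}.

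\begin{lemma}
\label{LAlg}(1) A plane $P$ of angle $\theta>0$ is Lagrangian, with $\Omega(P)=e^{i\theta}$, for some $\sigma$. If $\theta<\pi$ then $\sigma=\tau(P)/|\tau(P)|$.

(2) The Cayley planes span $V^\perp$. The products $\nu\wedge P$, with $P$ Cayley and $\nu\in P^\perp$, span $\Lambda^5$.
\end{lemma}

\begin{proof}
Write $P=e_1\wedge e_2\wedge e_3\wedge(\cos\theta\,e_4+\sin\theta\,\nu)$, where $e_1\wedge\dots\wedge e_4$ is Cayley and $\nu$ is a unit normal to it. The stabilizer $SU(2)$ of the $e_i$ is transitive on these normals. So we can choose $\sigma$, as in (ii), with $Je_4=\nu$. Then $\sigma(P)=\sin\theta=|\tau(P)|$, which proves (1).

A Cayley plane pairs nontrivially with $\Phi$ and is not self-dual, and its self-dual part is not a multiple of $\Phi$. It therefore has a component in each irreducible summand of $V^\perp$. Since $\Phi$ is a self-dual VCP form, its restriction to any $5$-plane has norm one. Thus every $5$-plane contains a Cayley plane.
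\end{proof}

\bigskip

Linearizing $\tau$ on graphs over a Cayley plane $P$ gives a Dirac operator $D$, from $P^\perp$-valued to $E_P$-valued functions. For $q\in E_P$ let $G(q)$ be the solution of $DG(q)=q\delta_0$ which is homogeneous of degree $-3$. The integral of an $E_P$-valued function will be called its \textit{charge}.

\subsection{Necks}

Let $P_j=e^{ij\pi/4}\R^4\subset\mathbb{C}^4$, with the calibrated orientation. The element $e^{i\pi/4}\operatorname{diag}(1,1,1,-1)$ of $SU(4)$ takes $P_j$ to $P_{j+1}$, and $P_{j+2}=P_j^\perp$. The space $\Lambda^2_7$ is spanned by $\omega$ and the forms
\[
\operatorname{Re}\sum a_{kl}dz_k\wedge dz_l,\qquad\operatorname{Im}\sum b_{kl}dz_k\wedge dz_l,
\]
with $a$ real self-dual and $b$ real anti-self-dual. Hence $E_{P_0}\cap E_{P_1}$ is a line.

A \textit{Lawlor pair} is a pair of Cayley planes $(P,Q)$ in a fixed small neighborhood of the $Spin(7)$-orbit of $(P_0,P_1)$. Since $\dim V=7$, the intersection $E_P\cap E_Q$ is still a line. So $P$ and $Q$ are special Lagrangian for a common structure, and their characteristic angles are near $\pi/4$ with sum $\pi$.

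Lawlor's construction (\cite{La}, see also \cite{J2}) gives a special Lagrangian $L\cong S^3\times\R$ asymptotic to $P\cup Q$. Its ends are graphs of $J\nabla(\pm c|x|^{-2})+O(|x|^{-4})$, with opposite signs and $c\neq0$, and derivatives decay correspondingly. After scaling $L$, the leading terms are $G(\sigma)$ over $P$ and $G(-\sigma)$ over $Q$, for a unit vector
\[
\sigma=\sigma(P,Q)=-\sigma(Q,P)\in E_P\cap E_Q.
\]
For the neck $t^{1/4}L$ they are $G(\pm t\sigma)$. Differentiating in $t$ gives a Jacobi field asymptotic to $G(\pm\sigma)$.

By equivariance $\sigma(P_j,P_{j+1})$ does not depend on $j$. By continuity,
\begin{equation}
\sigma(P,Q^\perp)=-\sigma(P,Q).\label{flip}
\end{equation}

\begin{lemma}
\label{LNeck}Let $D$ be the linearized Cayley operator of $L$. If $e=O(|x|^{-5})$, then $Du=e$ has a solution $u=O(|x|^{-3})$. The bounds are in scale-invariant H\"{o}lder norms and are uniform in the Lawlor pair.
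\end{lemma}

\begin{proof}
On a special Lagrangian, $D$ is $d^*\oplus d^+:\Omega^1\rightarrow\Omega^0\oplus\Omega^2_+$, up to constants and orientation. No indicial root lies in $(-3,0)$, so $D$ is Fredholm on sections with decay rate in this interval \cite{LM}. Its cokernel consists of pairs $(a,\beta)=O(|x|^{-3})$ with $da+d^*\beta=0$. The function $a$ is harmonic and hence zero. Then $\beta$ is closed. As $L\cong S^3\times\R$, it has a primitive which is $O(|x|^{-2})$. So $\int\beta\wedge\beta=0$, and $\beta=0$.

Thus there is a solution $u=O(|x|^{-2})$. On each end $D$ differs from the flat operator by terms of relative size $O(|x|^{-4})$. Convolution with $G$ then improves the decay to $O(|x|^{-3})$. Uniformity holds because the necks lie in a compact family.
\end{proof}

\subsection{Rigid Frameworks}

A \textit{framework} is a finite graph with a Cayley plane $P_a$ at each vertex $a$, such that adjacent planes form Lawlor pairs. Real weights $t_{ab}=t_{ba}$ on the edges produce charges
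\[
q_a=\sum_bt_{ab}\,\sigma(P_a,P_b)\in E_{P_a},\qquad\sum_aq_a=0.
\]

\begin{definition}
A framework is \textbf{rigid} if the $E_{P_a}$ span $V$, every system of charges $q_a\in E_{P_a}$ with sum zero is produced by some weights, and the zero system is produced by strictly positive weights.
\end{definition}

Rigidity is an open condition on the planes, because the map from weights to charges has the largest possible rank.

\begin{lemma}
\label{LFrame}Any four Cayley planes occur in some rigid framework, at vertices whose mutual distances in the graph are at least three.
\end{lemma}

\begin{proof}
We first construct one rigid framework. Use the affine hyperplane $\sigma+\sigma^\perp\subset V$, with coordinates $(v,w)\in\R^3\times\R^3$ in which $E_{P_0}$ and $E_{P_1}$ become $\{w=0\}$ and $\{v=0\}$. Choose three finite sets, all close to zero:

(a) a set $\mathcal{A}\subset\R^3$ on which no nonzero polynomial of degree at most two vanishes;

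(b) an affine basis $\mathcal{B}$ of $\R^3$;

(c) a basis $\mathcal{H}$ of the $3\times3$ matrices.

The first class of vertices consists of both Cayley planes over each $\{v=v_0\}$, $v_0\in\mathcal{A}$. The second class consists of both Cayley planes over each $\{w=w_0\}$, $w_0\in\mathcal{B}$, and over each $\{w=Hv\}$, $H\in\mathcal{H}$. Join every vertex of the first class to every vertex of the second. By (\ref{flip}), the weights $t_{ab}=1$ produce zero charges.

A functional annihilating all the systems produced by weights is a collection of affine functions, one for each vertex, which agree at the intersection point belonging to each edge. We must show that they are restrictions of a single affine function. By (b), those of the first class are restrictions of a function $\varphi(v,w)$ which is affine in each variable. By (a), each $\varphi(v,Hv)$ is affine in $v$. So the bilinear part $\varphi_2$ satisfies $\varphi_2(v,Hv)=0$, and it vanishes by (c). Hence $\varphi$ is affine, and by (a) it also gives the functions of the second class. This framework $\Gamma$ is rigid.

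Two rigid frameworks glued along a common edge form a rigid framework, since $E_P+E_Q=V$ for a Lawlor pair. If $g\in Spin(7)$ is close to the identity, we may move the two ends of one edge of $\Gamma$ by $g$, and then glue $g\Gamma$ along this edge. Since $Spin(7)$ is connected, repeating this with two disjoint edges in turn gives an arbitrarily long chain through any four translates of $\Gamma$. Choose these translates so that a vertex not used in the gluing carries the given plane.
\end{proof}

\section{\label{SApprox}Approximate Instantons}

From now on $M$ is as in Theorem \ref{T2}, and $V$ also denotes the bundle $\Lambda^4_7$. Submanifolds are closed, oriented, immersed and of dimension four, and may be disconnected. Their subsets are always taken in the domain of the immersion.

\subsection{Positive Cycles}

We identify a $4$-form $\alpha$ with the current $\eta\mapsto\int\eta\wedge\alpha$. A constant density gives a positive multiple of $\Phi$. The $V$-component of a harmonic $4$-form is parallel \cite[\S10.6]{J1}, so it is zero. By Lemma \ref{LAlg}(2), every harmonic $4$-form is therefore given by a smooth signed density, which can be chosen to depend linearly on the form. Adding a small density of this kind to $f$ preserves positivity. This proves Theorem \ref{T2}(1).

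Now let $T$ be a positive cycle with density $f$ and rational class. We say that a sequence $(N_j,k_j)$ of submanifolds and positive integers \textit{approximates} $f$ if $[N_j]=k_j[T]$ and $|N_j|/k_j\rightarrow f\,dx\,dP$, as measures on the bundle of all oriented $4$-planes.

\begin{lemma}
\label{LStart}There is a sequence which approximates $f$.
\end{lemma}

\begin{proof}
Replace each plane $P$ by the image of its disc of radius $r$ under the exponential map, divided by the volume of that disc. Integrating against $f\,dx\,dP$ gives a current which converges to $T$ in mass as $r\rightarrow0$. For fixed $r$, Riemann sums of this integral converge in the flat norm. So there is a positive rational combination $X$ of discs, with $|X|$ close to $f\,dx\,dP$, such that $X-T=Y+\partial S$ where $Y$ has small mass.

Apply the deformation theorem \cite[4.2.9]{Fed} to $Y$, using a very fine triangulation. Modulo boundaries, it replaces $Y$ by the sum of a real simplicial chain and a rational multiple of an integral current, both of small mass. The conditions that $X-Y$ be a cycle in the class $[T]$ are rational affine equations in the simplicial coefficients. Hence these coefficients may be taken rational, and then $k(X-Y)$ is an integral cycle for some $k$.

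By \cite[Theorem 1.1]{ABCD}, a $4$-dimensional integral cycle with nonzero class is a limit, with convergence of mass, of smooth closed submanifolds in that class. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} gives convergence of the measures on the bundle of planes.
\end{proof}

\subsection{Spreading the Sheets}

We need equidistribution at a scale where the submanifold looks flat.

\begin{definition}
A pair $(N,k)$ with $[N]=k[T]$ is \textbf{$\varepsilon$-uniform} at scale $h\leq\varepsilon$ if the following hold after all lengths are multiplied by $1/h$. We put $n=kh^4$.

(U1) The second fundamental form of $N$ and its first five derivatives are bounded by $\varepsilon$.

(U2) For every $1$-Lipschitz function $\varphi$ on the bundle of planes, supported over a unit ball and with $|\varphi|\leq1$,
\[
\left|\frac1n\int\varphi\,d|N|-\int\varphi f\,dx\,dP\right|\leq\varepsilon.
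\]
\end{definition}

As $\varepsilon\rightarrow0$, such pairs approximate $f$, and necessarily $n\rightarrow\infty$.

\begin{lemma}
\label{LSpread}Suppose $(N_j,k_j)$ approximates $f$, and let $\varepsilon>0$. There is a compact family of diffeomorphisms, as close to the identity as we wish, with the following property. For all large $j$, and then all small $h$, some finite union of images of $N_j$ under these diffeomorphisms is $\varepsilon$-uniform at scale $h$.
\end{lemma}

\begin{proof}
Composing the flows of finitely many vector fields gives diffeomorphisms $\phi_a$, for $a$ near $0\in\R^m$, such that $\phi_0=id$ and each map $a\mapsto\phi_a(x)$ is a submersion. Average over $a$ against a smooth probability density supported near $0$.

By the submersion property, the average of $|\phi_a(N_j)|/k_j$ has the form $p_{j,x}\,dx$, where $p_{j,x}$ is a measure on the planes at $x$. It is obtained by integrating a continuous kernel against $|N_j|/k_j$. So as $j\rightarrow\infty$ it converges weakly, uniformly in $x$, to the corresponding average of $f\,dP$. That average is uniformly close to $f\,dP$ when the probability density is concentrated.

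Fix a large $j$, and take $h$ so small that (U1) holds for all the $\phi_a(N_j)$. The averaged measure satisfies (U2) with $\varepsilon/2$. For fixed $h$ the test functions form a compact set. So we may replace the average by one over finitely many values of $a$, with equal weights.
\end{proof}

\subsection{Lowering the Angle}

\begin{lemma}
\label{LSurg}Given $\theta_0\in(0,1)$ there are $\ell,\delta_0>0$ such that, for each plane $P$ of angle at least $\theta_0/2$, there is a Cayley plane $Q$ with the following property.

Suppose that in some rescaled chart $\Phi$ is $\delta_0$-close to the flat form. Suppose $N$ contains two disjoint discs which are $\delta_0$-close in $C^1$ to the disc of radius $1/4$ in $P$ and the disc of radius $\ell$ in $Q$. Let the angle of $N$ along their boundaries be less than $\theta\in[\theta_0/2,\pi]$. Then the two discs, together with thin collars, can be replaced by a tube $S^3\times[0,1]$ of bounded volume and of angle less than $\theta$.
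\end{lemma}

\begin{proof}
By Lemma \ref{LAlg} we can write $P=e^{i\alpha/4}\R^4$, where $\alpha$ is its angle. Consider
\[
\{\gamma(t)x:x\in S^3,\ t\leq0\},\qquad\gamma(t)^4=4^{-4}e^{i\alpha}+t,\qquad\gamma(0)=e^{i\alpha/4}/4.
\]
This is Lagrangian, and its phase is the argument of $(\gamma^4)'$, which is zero. It is bounded by the sphere of radius $1/4$ in $P$, and is asymptotic to $Q=P_1$. Cut it off at a large radius $\ell$, and perturb it slightly to meet the two given boundaries. We obtain a tube of angle less than $\theta_0/2$, compatible with the orientations. It remains to round the corners.

Let $\Sigma$ be a corner sphere. For a unit normal $\nu$ to $\Sigma$, the angle of $T\Sigma\wedge\nu$ is the spherical distance from $\nu$ to the normal which completes $T\Sigma$ to a Cayley plane. The incoming and outgoing directions therefore lie in an open cap of radius $\theta$. These caps are contractible. So the two directions are joined within them by paths $\nu(x,t)$, $|t|\leq1$, which are smooth in $x\in\Sigma$.

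For small $r$, replace the broken curve transverse to $\Sigma$ at $x$ by the curve with velocity $\nu(x,t/r)$. This causes a displacement of size $O(r)$, which we undo over a length $\sqrt r$. As $r\rightarrow0$ the new tangent planes approach the planes $T\Sigma\wedge\nu(x,t)$, so their angles are less than $\theta$.
\end{proof}

\bigskip

The operation takes place in a ball, so it preserves the homology class.

\begin{proposition}
\label{PAngle}For every $\theta_0>0$, the density $f$ is approximated by submanifolds whose tangent planes all have angle less than $\theta_0$.
\end{proposition}

\begin{proof}
Let $H(\theta)$ be this statement with the bound $\theta$. We first prove $H(\pi)$. The planes of angle $\pi$ have codimension four. So we may assume that each $N_j$ in Lemma \ref{LStart} is tangent to them at finitely many points only.

For a Cayley plane $Q$ with unit normal $\nu$, the immersion
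\[
S^1\times S^3\rightarrow Q\oplus\R\nu,\qquad(t,x)\mapsto(3-\sin2t)\,x+\sin t\,\nu,
\]
never has angle $\pi$. After flattening near $t=\pi/2$ it contains a Cayley disc. Add a tiny, suitably placed copy of it near each of the finitely many points, and apply Lemma \ref{LSurg}. The volume involved is arbitrarily small, so $H(\pi)$ holds.

Next we show that $H(\theta)$ implies $H(\theta-\delta/4)$ for $\theta\in[\theta_0,\pi]$, where $\delta>0$ is small and depends only on $\theta_0$. This will finish the proof. Let $N_j$ be given by $H(\theta)$, let $\alpha$ be its angle, and put $\sigma=\tau/|\tau|$ where $\alpha>0$. Apply Lemma \ref{LSpread} to obtain an $\varepsilon$-uniform $N$, and carry $\alpha$ and $\sigma$ to each copy of $N_j$. We work at scale $h$, and write $o(1)$ for quantities tending to zero with $\varepsilon$.

We may assume that $\alpha$ and $\sigma$ vary by $o(1)$ on bounded intrinsic balls which meet the \textit{bad set} $\{\alpha\geq\theta-\delta/2\}$. Such a ball is then $o(1)$-close to a plane which is Lagrangian for $\sigma$, with phase $\alpha$.

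Fix a smooth radial function $\psi$ on $\R^4$, supported in $\{|x|<2\}$, with
\[
\Delta\psi\leq0\ \text{ for }|x|\geq\tfrac1{10},\qquad\Delta\psi\leq-1\ \text{ for }\tfrac1{10}\leq|x|\leq\tfrac32.
\]
Choose a maximal $1$-separated set of points $y$ in the bad set, and move $N$ by the normal field $\delta\sum_yJ\nabla\psi(\cdot-y)$. The supports have bounded overlap. By the formula for the phase of a Lagrangian graph, the new angle is at most
\[
\alpha+\delta\sum_y\Delta\psi(\cdot-y)+O(\delta^2)+o(1).
\]
This is less than $\theta-\delta/4$ outside the balls of radius $1/10$ about the points $y$.

We remove the balls of radius $1/4$ about these points by Lemma \ref{LSurg}. For each $y$ we need a disc of $N$ which is $\delta_0$-close to a prescribed Cayley disc of radius $\ell$ centered at $y$. By (U1) and (U2), the centers of suitable discs fill a volume at least $cn$, with $c>0$ independent of $\varepsilon$. On the other hand, the part of $N$ where $\alpha\geq\theta_0/2$ has volume $o(n)$ in every ambient ball of bounded radius. So such a ball contains $o(n)$ of the points $y$. We can therefore choose the discs one after another, disjoint from each other and from the region that was moved.

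The resulting submanifold has angle less than $\theta-\delta/4$. Only a fraction $o(1)$ of the volume has changed, so these submanifolds still approximate $f$.
\end{proof}

\subsection{Balancing}

Every section of $V$ integrates to zero over an instanton. We arrange that this nearly holds for $N$. For sections $\eta$ of $V$, in the rescaled metric, put
\[
\|\eta\|_0=\int_M\sup_{B(x,1)}(|\eta|+|\nabla\eta|)\,dx,\qquad\|\eta\|_1=\|\nabla\eta\|_0.
\]
Since $V$ has no parallel section, the Poincar\'{e} inequality of the original metric gives
\begin{equation}
\int_M|\eta|\leq Ch^{-1}\|\eta\|_1.\label{poinc}
\end{equation}

\begin{proposition}
\label{PBal}For every $\varepsilon>0$ there is an $\varepsilon$-uniform pair $(N,k)$, of class $C^{10}$ and of angle less than $\varepsilon$, such that for all sections $\eta$ of $V$,
\begin{equation}
\left|\frac1n\int_N\eta\right|\leq\varepsilon\|\eta\|_1.\label{bal}
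\end{equation}
\end{proposition}

\begin{proof}
Let $\pi_7$ be the projection to $V$. The operator $v\mapsto\pi_7\mathcal{L}_v\Phi$ on vector fields is a multiple of $d:\Omega^1\rightarrow\Omega^2_7$. Its adjoint is a restriction of the Dirac operator. So the adjoint has injective symbol, and its kernel consists of parallel sections. Hence the operator maps $C^{10,1/2}$ onto $C^{9,1/2}$. The same is true when $\Phi$ is replaced by a nearby smooth form.

Write $T=T_1+T_2$ and $f=f_1+f_2$. Here $T_1$ has rational class and is a small positive multiple of the sum of $\Phi$ and a small harmonic form. Both summands are then positive cycles with rational classes. By Proposition \ref{PAngle}, approximate $f_i$ by $(N^i_j,k_j)$ of angle less than $\varepsilon/2$. Taking multiple copies makes $k_j$ the same for both.

Let $T_i'$ be the average of the currents $\phi_a(N^i_j)/k_j$, as in Lemma \ref{LSpread}. Averaging is a smoothing operator. So $T_i'$ is a smooth form, and is as close to $T_i$ in $C^{12}$ as we wish if the density of $a$ is concentrated and then $j$ is large. Since $\pi_7T=0$, the implicit function theorem gives a diffeomorphism $\Psi$, close to the identity in $C^{10}$, with
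\[
\pi_7(\Psi_*T_1'+T_2')=0.
\]
Now finish the proof of Lemma \ref{LSpread} with the submanifolds $\Psi\phi_a(N^1_j)\sqcup\phi_a(N^2_j)$. Their average annihilates every $\eta$. For fixed $h$, the set $\{\|\eta\|_1\leq1\}$ is precompact in $C^0$. So a sufficiently fine finite average satisfies (\ref{bal}).
\end{proof}

\section{\label{SExact}Deformation to Instantons}

We take $N$ from Proposition \ref{PBal} and work in the rescaled metric. The notation $a\lesssim b$ means $a\leq Cb$, where $C$ depends only on $M$, $\Phi$, $f$ and $Z$. The necks will have size $\lambda$. We write $o(1)$ for a quantity which is arbitrarily small when $\lambda$ is small and then $\varepsilon$ is small, all other parameters being fixed.

A \textit{sheet} is an intrinsic ball in $N$ of a large fixed radius. On ambient balls of bounded radius we use normal coordinates and trivialize $V$ by radial parallel transport. We then regard each sheet as part of an affine Cayley plane. The errors made in this way tend to zero with $\varepsilon$, so they are negligible against any power of $\lambda$.

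For $R\geq1$, choose a maximal $R$-separated set $\{x_i\}$ in $M$. Choose a partition of unity $\chi_i$ with $\chi_i=1$ on $B(x_i,R/4)$, with support in $B(x_i,2R)$, and with $|\nabla^l\chi_i|\lesssim R^{-l}$. Unless otherwise stated, $R=1$.

\subsection{Placing the Necks}

For each $z\in Z$, property (U2) gives a point $y_z\in N$ from which $z$ is reached by a normal geodesic of length tending to zero with $\varepsilon$.

Choose a maximal $1$-separated set $\mathcal{Y}$ in $N$. Let $I_i$ consist of its points within ambient distance $5$ of $x_i$. By (U2), the size of $I_i$ is comparable to $n$. Moreover, for each $y\in I_i$, a fixed fraction of the $\hat y\in I_i$ satisfy $E_y+E_{\hat y}=V$ with uniform transversality. Choose one such partner $\hat y$ for each $y$, so that each point of $I_i$ is used a bounded number of times.

Make $I_i$ the vertex set of an expander graph, with degrees bounded above and Cheeger constant bounded below \cite{HLW}. By the max-flow min-cut theorem, \textit{a bounded function on $I_i$ with sum zero is the divergence of a uniformly bounded flow on the edges}.

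For each edge $yy'$ of each of these graphs, Lemma \ref{LFrame} gives a rigid framework containing the planes of the four sheets centered at $y,\hat y,y',\hat y'$. We call these sheets its \textit{terminals}. By compactness and openness, we need only small perturbations of finitely many frameworks. For each remaining vertex we shall choose a \textit{helper}. This is a sheet centered in $B(x_i,1)$ whose plane is within a small fixed distance of the plane at that vertex.

We call the resulting configuration of sheets a \textit{link}. Its planes form a rigid framework, with uniform bounds. Two adjacent sheets of a link cross at exactly one point, if the radius of a sheet is large enough. This determines two \textit{crossing points} on $N$.

\begin{lemma}
\label{LPlace}There is $s>0$, independent of $\varepsilon$, such that for small $\varepsilon$ the helpers can be chosen with all crossing points and all the $y_z$ at intrinsic distance at least $s$ from each other.
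\end{lemma}

\begin{proof}
Choose the center of each helper independently, and uniformly among the allowed points. These fill a volume comparable to $n$. For fixed $s$ and small $\varepsilon$, properties (U1) and (U2) give three bounds.

(a) A given helper contains a given point of $N$ with probability $\lesssim1/n$.

(b) It passes within $s$ of a given point of $M$ with probability $\lesssim s^4$.

(c) There are $\lesssim n$ links near a given point of $M$, and $\lesssim s^4n$ of them have a terminal passing within $s$ of it.

It follows that the expected number of crossing points in a given intrinsic $s$-ball is $\lesssim s^4$. Indeed, the ball meets terminals of only boundedly many links, and for these we apply (b) to the adjacent helper. For a crossing point on a helper we apply (a), together with (b) if the other sheet is a helper and (c) if it is a terminal.

Regard the choice of all helpers in one link as one random variable. For each pair of links, consider the event that they have crossing points less than $s$ apart. By the preceding estimate and independence, the probabilities of the events involving a given link have sum $\lesssim s^4$.

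Consider also the event that a crossing point of one link is within $s$ of another crossing point of the same link, or of some $y_z$. Terminals are at distance at least three in the framework. So for any two edges, some helper belongs to exactly one of them. By (b), this event too has probability $\lesssim s^4$.

For small $s$, the total for each link is at most $1/8$. Every event involves at most two links. The Lov\'{a}sz local lemma \cite[Lemma 5.1.1]{AS}, with each event given a weight of twice its probability, shows that all the events can be avoided.
\end{proof}

\bigskip

Fix this choice and this $s$. On each link, take positive weights $t_{ab}$, bounded above and below, which produce zero charges. At each crossing, replace the two sheets by the neck $\lambda t_{ab}^{1/4}L$ inside radius $s/8$, and cut off its two graphs between the radii $s/8$ and $s/4$. Call the result $N_0$.

It is homologous to $N$. It is connected, because the links join all the sheets of each $I_i$, neighboring sets $I_i$ overlap, and $M$ is connected.

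\subsection{The Instanton Equation}

Let $\rho\in[\lambda,1]$ be the distance along $N_0$ to the middle of the nearest neck, truncated at both ends. Let $|\cdot|_{(l)}$ be the $C^{l,1/2}$ norm on a ball of radius comparable to $\rho$, with derivatives measured at scale $\rho$. Let $E\subset V$ be the bundle over $N_0$ whose fiber is $E_P$, for the Cayley plane $P$ nearest to the tangent plane. For normal fields $u$ and sections $e$ of $E$, put
\[
\|u\|=\sup\rho^3|u|_{(1)},\qquad[u]=\lambda^3\sup|u|_{(1)},\qquad\|e\|=\sup\frac{|e|_{(0)}}{\rho^{-3}+\lambda\rho^{-5}}.
\]
Note that $[u]\leq\|u\|$. The weight $\rho^{-3}+\lambda\rho^{-5}$ has integral $\lesssim n$ over the part of $N_0$ in any ambient unit ball.

For $[u]$ small, $N_u=\exp(\lambda^4u)$ is an immersion. Let $F(u)$ be the projection to $E$ of $\lambda^{-4}\tau(TN_u)$, after parallel transport back to $N_0$. Then $N_u$ is an instanton if and only if $F(u)=0$. Let $D$ be the derivative of $F$ at zero.

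We also keep track of two functionals on sections of $V$,
\[
\mu(u)(\eta)=\frac1{\lambda^4n}\int_{N_u}\eta,\qquad m(e)(\eta)=\frac1n\int_{N_0}\langle e,\eta\rangle.
\]
By Stokes' theorem, the derivative of $\mu$ at zero is
\[
(\mu'u)(\eta)=\frac1n\int_{N_0}\iota_ud\eta.
\]
We write $\|\cdot\|_0^*$ and $\|\cdot\|_1^*$ for the norms dual to $\|\cdot\|_0$ and $\|\cdot\|_1$.

A \textit{neutral sum} is a sum of sections of $E$, each of which has charge zero, is supported in the part of one sheet where $\rho\geq\sqrt\lambda$, and satisfies $|e|_{(0)}\lesssim\rho^{-3}$. We require that only boundedly many of these sheets meet any intrinsic unit ball.

\begin{lemma}
\label{LEst}For $[u]$ and $[v]$ small, we have

(1) $\|F(u)-F(v)-D(u-v)\|+\|\mu(u)-\mu(v)-\mu'(u-v)\|_1^*\lesssim([u]+[v])\|u-v\|$;

(2) $\|\mu(u)-m(F(u))\|_0^*\lesssim([u]+o(1))\|F(u)\|$;

(3) $\|\mu'u-m(Du)\|_0^*\leq o(1)\|u\|$, $\ \|\mu'u\|_1^*\lesssim\|u\|$ and $\|m(e)\|_0^*\lesssim\|e\|$;

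(4) $\|\mu(0)\|_1^*\lesssim1$, and $F(0)$ is a neutral sum up to an error of norm $o(1)$.
\end{lemma}

\begin{proof}
The section $\lambda^4F(u)$ is a uniformly smooth function of $\lambda^4u/\rho$ and $\lambda^4\nabla u$. So the first remainder in (1) is bounded by a constant times
\[
\lambda^4\rho^{-2}(|u|_{(1)}+|v|_{(1)})|u-v|_{(1)}\leq([u]+[v])\|u-v\|\,\lambda\rho^{-5}.
\]
For the second, express $\mu(u)-\mu(v)$ as the integral of $d\eta$ over the homotopy from $N_v$ to $N_u$. Along it, points and tangent planes stay within $O([u]+[v])$ of those of $N_0$.

Near a Cayley plane $P$, the projection of $\tau$ to $E_P$ is a submersion with the same zeros as $\tau$. Hence the remaining component of $\tau$ is bounded by this projection times a multiple of the distance to $P$. This gives (2).

Differentiate $\int_{N_u}\eta=\int_{N_u}\langle\tau,\eta\rangle$ at zero. All the terms other than $m(Du)$ contain a factor $|\tau(TN_0)|\lesssim\lambda^4$. They contribute $\lesssim\lambda^4\log(1/\lambda)\|u\|\|\eta\|_0$. The other two bounds in (3) follow by integrating the weights.

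Each neck changes the current $N$ by the boundary of a $5$-current of mass $\lesssim\lambda^4$. Together with (\ref{bal}), this bounds $\mu(0)$. Finally, up to $o(1)$, the section $F(0)$ is supported in the cut-off annuli, and has charge $-t_{ab}\sigma(P_a,P_b)$ on the annulus in sheet $a$. These charges add up to zero on each sheet of each link.
\end{proof}

\subsection{The Linearized Equation}

We invert $D$ approximately in three steps. The first takes place on individual sheets.

\begin{lemma}
\label{LNeutral}For a neutral sum $e$ and large $R$, there is $u$ with
\[
\|u\|\lesssim\log R,\qquad[u]=o(1),\qquad\|Du-e\|\lesssim1/R+o(1).
\]
\end{lemma}

\begin{proof}
Convolve each summand with $G$, on the plane which approximates $N$ out to distance $2R$. The result is $\lesssim\rho^{-2}$ near the support. Since the charge is zero, it is $\lesssim r^{-4}$ at a large distance $r$. Cutting off between $R$ and $2R$ leaves an error $\lesssim R^{-5}$. At most $O(r^4)$ summands lie within distance $r$ of a given point. So the sum of the solutions is $\lesssim\rho^{-2}+\log R$, and the total error is $\lesssim1/R$.

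To obtain a normal field on $N_0$, cut off also at $\rho\sim\lambda^{3/4}$ around every crossing point. This gives an error $\lesssim\rho^{-3}\lesssim\lambda^{1/2}\cdot\lambda\rho^{-5}$ there. On the support of the resulting field, $D$ differs from the flat operator by terms of relative size $O(\lambda)$. Finally $[u]\lesssim\lambda^{3/2}\log R$.
\end{proof}

\bigskip

The second step uses the necks to move charge between sheets.

\begin{lemma}
\label{LRoute}Suppose $\|e\|\lesssim1$, and $|m(e)(\chi_i\xi)|\leq\kappa$ for all $i$ and all unit $\xi\in V_{x_i}$. Then for large $R$ there is $u$ with
\[
\|u\|\lesssim\log R,\qquad\|Du-e\|\lesssim1/R+\kappa+o(1).
\]
\end{lemma}

\begin{proof}
We treat each $\chi_ie$ separately. Its part in the region $\rho\leq2\sqrt\lambda$ is $\lesssim\lambda\rho^{-5}$. Solve for this part on each neck by Lemma \ref{LNeck}. After scaling, the solutions are $\lesssim\rho^{-3}$. Cut them off at $\rho\sim s/16$ and subtract their images under $D$. Up to $o(1)$, this leaves a section $e_i$ supported where $\rho\geq\sqrt\lambda$, with $|e_i|_{(0)}\lesssim\rho^{-3}$.

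Constant sections of $V$ are closed in the flat model. By the computation in Lemma \ref{LEst}(3), the total charge has therefore changed by $o(1)$ for each neck. So the total charge of $e_i$ is $\lesssim(\kappa+o(1))n$.

Split $e_i$ by a partition of unity on $N$ subordinate to the balls of radius $2$ about $\mathcal{Y}$. The pieces have bounded charges $q_y\in E_y$, for $y\in I_i$. Their mean $\bar q\in V$ satisfies $|\bar q|\lesssim\kappa+o(1)$. Write $q_y-\bar q$ as the divergence of a bounded $V$-valued flow $w_{yy'}$ on the expander.

For each $y$, fix a bounded linear splitting $V\rightarrow E_y\oplus E_{\hat y}$ of the sum map which is the inclusion on $E_y$. It turns any vector of $V$ into charges on the two sheets $y$ and $\hat y$. For the link of the edge $yy'$, prescribe in this way the charge $w_{yy'}$ on $y,\hat y$, the charge $-w_{yy'}$ on $y',\hat y'$, and zero on the helpers. By rigidity, bounded weights produce these charges.

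The Jacobi field which changes the size of a neck is $\lesssim\rho^{-3}$. When it is cut off at $\rho\sim s/16$, its image under $D$ has charges $\mp\sigma+o(1)$ on the two sheets. Subtract the combination of these images which carries the prescribed charges. For each $y$, also discard bump functions on $y$ and $\hat y$ carrying the charge $\bar q$. Since partners are used boundedly often, what we discard has norm $\lesssim\kappa+o(1)$.

What remains has zero charge on each helper and on each sheet of $I_i$. The crossing points are $s$-separated, so all these pieces have bounded overlap, even after summing over $i$. Thus the remainder is a neutral sum, and Lemma \ref{LNeutral} applies.
\end{proof}

\bigskip

The third step moves all sheets together. Take the set $\{x_i\}$ at scale $R$. Let $\zeta_i$ be a standard bump function of integral one in $B(x_i,R/4)$, and define
\[
\Pi_R\eta=\sum_i\chi_i\eta_i,\qquad\eta_i=\int\zeta_i\eta\in V_{x_i}.
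\]
Then $\Pi_R(\chi_i\xi)=\chi_i\xi$. In our trivializations the connection forms are $O(h^2R)$. By (\ref{poinc}), their contribution to the estimates below is $o(1)\|\eta\|_1$. In particular, the local Poincar\'{e} inequality gives $\|\eta-\Pi_R\eta\|_0\lesssim R\|\eta\|_1$. So every functional $p$ satisfies
\begin{equation}
\|p-p\circ\Pi_R\|_1^*\lesssim R\|p\|_0^*.\label{high}
\end{equation}

\begin{lemma}
\label{LCoarse}Let $R\geq1$ and $\|p\|_1^*\leq1$. There is $u$ with
\[
\|u\|\lesssim1,\quad[u]=o(1),\quad\|Du\|\lesssim1/R+o(1),\quad\|\mu'u-p\circ\Pi_R\|_1^*=o(1).
\]
The values $u(y_z)$ can be prescribed to be any normal vectors of length at most one.
\end{lemma}

\begin{proof}
For neighboring $i,j$, choose a vector field $W_{ij}$ supported in $B(x_i,5R)$, with divergence $\zeta_j-\zeta_i$ and $|\nabla^lW_{ij}|\lesssim R^{-7-l}$. Up to connection terms, $\int\nabla_{W_{ij}}\eta=\eta_i-\eta_j$. Therefore
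\[
|p(\Pi_R\eta)|\leq\|\Pi_R\eta\|_1\lesssim R^7\sum_{i,j}\left|\int\nabla_{W_{ij}}\eta\right|+o(1)\|\eta\|_1.
\]
By the Hahn-Banach theorem there are $c_{ij}\in V_{x_i}$, with $|c_{ij}|\lesssim R^7$, such that $p(\Pi_R\eta)$ differs from $\sum\int\langle c_{ij},\nabla_{W_{ij}}\eta\rangle$ by $o(1)\|\eta\|_1$. By fact (iii), this sum equals $\int_Md\eta(S)$ for a field of $5$-vectors $S$ with $|\nabla^lS|\lesssim R^{-l}$.

By Lemma \ref{LAlg}(2), the operator
\[
B_xS=\int\sum_\nu\langle S,\nu\wedge P\rangle\,\nu\wedge P\ f(x,P)\,dP
\]
on $5$-vectors is uniformly positive definite. Here $\nu$ runs over an orthonormal basis of $P^\perp$. At a point of $N$ with tangent plane $P$, put
\[
u=\sum_\nu\langle B^{-1}S,\nu\wedge P\rangle\,\nu.
\]
Property (U2) gives $n^{-1}\int_N\iota_ud\eta=\int_Md\eta(S)+o(1)\|\eta\|_1$. The derivatives of $P$ and $B$ are $o(1)$, so those of $u$ are $\lesssim1/R+o(1)$.

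To correct the value at $y_z$, add a constant normal vector cut off at intrinsic distance $R$ from $y_z$. This changes $\mu'u$ by $O(R^4/n)=o(1)$. Finally transfer $u$ to $N_0$ by cutting off at $\rho\sim\lambda^{3/4}$, as before.
\end{proof}

\begin{proposition}
\label{PLin}There is a constant $C_0$ such that the following holds for small $\lambda$, and then small $\varepsilon$. Given $e$ and $p$, put $a=\|e\|+\|p\|_1^*$. Then there is $u$, vanishing at each $y_z$, with $\|u\|\leq C_0a$ and
\[
\|Du-e\|+\|\mu'u-p\|_1^*\leq\frac a4+C_0\|p-m(e)\|_0^*.
\]
\end{proposition}

\begin{proof}
Assume $a=1$, and put $\kappa=\|p-m(e)\|_0^*$. Apply Lemma \ref{LCoarse} to $p$ at scale one, obtaining $u_1$. Since $\Pi_1$ fixes $\chi_i\xi$, Lemma \ref{LEst}(3) gives
\[
|m(e-Du_1)(\chi_i\xi)|\lesssim\kappa+o(1).
\]
Lemma \ref{LRoute}, with the parameter $R^2$, now gives $u_2$ with $\|u_2\|\lesssim\log R$ and
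\[
\|D(u_1+u_2)-e\|\lesssim R^{-2}+\kappa+o(1).
\]
By Lemma \ref{LEst}(3), the functional $p_2=p-\mu'(u_1+u_2)$ satisfies
\[
\|p_2\|_1^*\lesssim\log R,\qquad\|p_2\|_0^*\lesssim R^{-2}+\kappa+o(1).
\]
Apply Lemma \ref{LCoarse} to $p_2$ at scale $R$, obtaining $u_3$. Prescribe its values so that $u=u_1+u_2+u_3$ vanishes at each $y_z$. Then $\|u\|\lesssim\log R$, and by (\ref{high}),
\[
\|Du-e\|+\|\mu'u-p\|_1^*\lesssim\frac{\log R}R+R\kappa+o(1).
\]
It remains to fix $R$ large.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (1) was proved in section \ref{SApprox}. For (2), let $\gamma>0$ be a constant, small in terms of $C_0$.

We first improve $N_0$ without changing the sizes of the necks. Let $R$ be large. By Lemma \ref{LEst}(4), we can apply Lemma \ref{LNeutral} to $-F(0)$ with the parameter $R^2$. This gives $v$ with $\|v\|\lesssim\log R$ and $[v]=o(1)$. By Lemma \ref{LEst},
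\[
\|F(v)\|+\|\mu(v)\|_0^*\lesssim R^{-2}+o(1),\qquad\|\mu(v)\|_1^*\lesssim\log R.
\]
Add to $v$ the field given by Lemma \ref{LCoarse} for $-\mu(v)$ at scale $R$, and call the sum $u_0$. We prescribe the values at the $y_z$ so that $N_{u_0}$ passes through $Z$. By (\ref{high}) and Lemma \ref{LEst}(1),
\[
[u_0]=o(1),\qquad\|F(u_0)\|+\|\mu(u_0)\|_1^*\lesssim\frac{\log R}R+o(1).
\]
Choose $R$, then $\lambda$, then $\varepsilon$, so that both quantities are at most $\gamma$.

Given $u_l$, put $a_l=\|F(u_l)\|+\|\mu(u_l)\|_1^*$. Apply Proposition \ref{PLin} to $e=F(u_l)$ and $p=\mu(u_l)$, and subtract the resulting field from $u_l$ to obtain $u_{l+1}$. Suppose inductively that $a_i\leq2^{-i}\gamma$ for $i\leq l$. Then $[u_l]$ and $[u_{l+1}]$ are at most $(1+2C_0)\gamma$. Parts (1) and (2) of Lemma \ref{LEst} give
\[
a_{l+1}\leq\left(\tfrac14+CC_0(1+2C_0)\gamma+o(1)\right)a_l\leq\tfrac12a_l.
\]
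So the $u_l$ converge to a solution $u$ of $F(u)=0$.

The immersion $A=N_u$ is Cayley and of class $C^{1,1/2}$. Being minimal, it is smooth after reparametrization. It is connected, contains $Z$, and has class $k[T]$. As $\lambda\rightarrow0$, the necks occupy a vanishing fraction of its volume, and away from them $A$ is $C^1$-close to $N$. Letting $\lambda$ and $\varepsilon$ tend to zero, we conclude from (U2) that $|A|/k\rightarrow f\,dx\,dP$. In particular $A/k\rightarrow T$.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{T1}]
The holonomy group acts irreducibly on $V$, so Theorem \ref{T2} applies. The rational classes in an open cone span $H_4(M,\mathbb{Q})$. A fixed closed immersed $4$-manifold is nowhere dense, whereas the $A_j$ meet any given open set for large $j$. Hence infinitely many of their images are distinct.
\end{proof}

\section{Concluding Remarks}

The argument gives no useful bound on the multiple $k$. It also leaves most double points of $N$ unresolved, so we make no claim about embedded instantons. Although instantons pass through every point, one should not expect them to fit together into a smooth fibration; see \cite{LMR}.

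The corresponding question for the twofold VCP is not settled here. A double point of an associative submanifold is a phenomenon of codimension one. Each neck therefore brings one equation along with its one parameter, and Lemma \ref{LRoute} has no direct analog. For a closed $G_2$-manifold $X$ with $b_1=0$, Theorem \ref{T2} does produce instantons in $X\times S^1$. However, the cycles coming from instantons and branes of $X$ are not strictly positive, and our construction does not reach them.

\end{document}
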